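\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newtheorem{subsec}[equation]{}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fp}{\mathfrak{p}}
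\newcommand{\LV}{\mathrm{LV}}
\newcommand{\CF}{\mathrm{CF}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Der}{\mathrm{Der}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\qs}{\mathrm{qs}}
\newcommand{\Gss}{G^{\mathrm{ss}}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ctil}{\tilde c}

\title[Uniqueness and models of $G$-varieties]
{Uniqueness and equivariant models of $G$-varieties of arbitrary complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group over an algebraically closed field of
characteristic 0, and let $Y$ be a normal $G$-variety. The Luna--Vust system
of $Y$ consists of its Borel eigenfunctions, its colors, and its invariant
valuations. We prove that this system determines $Y$ up to equivariant
birational isomorphism, and that every isomorphism of such systems comes from
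a birational map after a correction by the maximal torus. Both assertions were
conjectured in 2009 by Losev, who had proved them for spherical varieties.

We deduce a necessary and sufficient condition for a quasi-projective $Y$,
for instance an arbitrary homogeneous space $G/H$, to have an equivariant
model for a given model of $G$.
\end{abstract}

\maketitle

\section{Introduction}

\begin{subsec}
Throughout, $k$ is an algebraically closed field of characteristic 0,
$G$ is a connected reductive $k$-group, and $Y$ is a normal irreducible
$G$-variety. Suppose that $k$ is algebraic over a subfield $k_0$ and that
$G_0$ is a $k_0$-model of $G$. When does $Y$ descend to a $G_0$-variety
over $k_0$?

Borovoi \cite{Bo} answered this question under the hypothesis that $Y$
already descends for some inner form of $G_0$. For spherical $Y$, Borovoi and
Gagliardi \cite{BG} removed the hypothesis. Their answer is stated in terms of
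combinatorial invariants, which determine a spherical homogeneous space by
Losev's uniqueness theorem \cite{Lo1}. Beyond the spherical case, Langlois
\cite{La} described the varieties whose orbits are spherical. Moser-Jauslin
and Terpereau \cite{MT} expressed descent for $G/H$ through cochains with
values in $G(k)$, and determined which models extend to a given embedding.
What has been missing is a uniqueness theorem for general $Y$.
We prove such a theorem and apply it to descent.
\end{subsec}

\begin{subsec}
Fix a Borel subgroup $B\subset G$ and a maximal torus $T\subset B$.
Let $S$ be the set of simple roots, and let $P_\alpha\supset B$ be the minimal
parabolic subgroup attached to $\alpha\in S$. Set $K=k(Y)$. For a character
$\chi$ of $B$, let $K_\chi\subset K$ be the corresponding eigenspace, and put
\[
F=K_0=K^B,\qquad \Lambda=\{\chi\mid K_\chi\ne0\},\qquad
\sF=\bigoplus_{\chi\in\Lambda}K_\chi\subset K.
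\]
The transcendence degree of $F$ is the \emph{complexity} of $Y$, and $Y$ is
\emph{spherical} if $F=k$. The ring $\sF$ is a Laurent polynomial ring over
$F$. Its group of units $\sF^\times$ consists of the nonzero
$B$-eigenfunctions.

A \emph{color} is a $B$-stable prime divisor of $Y$ that is not $G$-stable.
Let $\sD$ be the set of colors, and $\sD(\alpha)$ the set of those that are
not $P_\alpha$-stable. The order of vanishing along $D\in\sD$ gives a
homomorphism $v_D\colon\sF^\times\to\Z$.
A valuation of a function field is \emph{geometric} if it is a nonnegative
rational multiple of the valuation of a prime divisor on a normal birational
model. Let $\sV$ be the set of restrictions to $\sF^\times$ of the
$G$-invariant geometric valuations of $K$.
Following \cite{Lo2}, we call
\[\LV(Y)=(\sF,\sD,\sV)\]
the \emph{Luna--Vust system} of $Y$. It is an equivariant birational invariant.
\end{subsec}

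\begin{subsec}\label{ss:iso}
An \emph{isomorphism} $\LV(Y)\to\LV(Y')$ consists of a $k$-algebra
isomorphism $\psi\colon\sF\to\sF'$ and a bijection $\iota\colon\sD\to\sD'$
such that, for all $\chi$, $\alpha$, $D$,
\[
\psi(K_\chi)=K'_\chi,\qquad \iota(\sD(\alpha))=\sD'(\alpha),\qquad
v_{\iota(D)}\circ\psi=v_D,\qquad \sV'\circ\psi=\sV.
\]
The group $T(k)$ acts on $\LV(Y)$ by automorphisms, naturally on $\sF$ and
trivially on $\sD$.

Losev \cite[Section 5, Conjectures 3 and 4]{Lo2} conjectured that $\LV(Y)$
determines the equivariant birational type of $Y$, and that the equivariant
birational automorphisms of $Y$ surject onto the automorphisms of $\LV(Y)$
modulo $T(k)$. Our main result proves both conjectures.
\end{subsec}

\begin{theorem}[Theorem \ref{t:unique}]\label{t:unique'}
Let $Y$ and $Y'$ be normal irreducible $G$-varieties, and let
$m\colon\LV(Y)\to\LV(Y')$ be an isomorphism. Then there exists $a\in T(k)$
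such that $m\circ a$ is induced by a $G$-equivariant birational isomorphism
between $Y$ and $Y'$. This birational isomorphism is determined by $m\circ a$.
\end{theorem}

\begin{subsec}\label{ss:CF}
To a closed irreducible $G$-stable subset $W\subset Y$ one attaches a pair of
sets: the colors containing $W$, and the elements of $\sV$ given by the
$G$-stable prime divisors containing $W$. Let $\CF(Y)$ be the set of all these
pairs. By Luna--Vust theory, an equivariant birational map between normal
$G$-varieties is an isomorphism if and only if it matches their sets $\CF$;
see \cite{LV}, \cite[Section 3]{Kn93}, and \cite[Section 14]{Ti}.
The group $T(k)$ acts trivially on $\CF(Y)$, and
$\CF(G/H)=\{(\emptyset,\emptyset)\}$. This gives:
\end{subsec}

\begin{corollary}
Two normal irreducible $G$-varieties are isomorphic if and only if some
isomorphism of their Luna--Vust systems matches their sets $\CF$.
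In particular, two closed subgroups $H,H'\subset G$ are conjugate if and only
if $\LV(G/H)\simeq\LV(G/H')$.
\end{corollary}

\begin{example}
The valuations cannot be omitted. Let $G=\SL_2$, let $p\in k[u]$ be
nonconstant and squarefree, and set
\[Y_p=\{(x,u)\in\mathfrak{sl}_2\times\mathbb{A}^1\mid \det x=p(u)\}.\]
This threefold is smooth and affine. If $U$ is the unipotent radical of $B$,
then $k[Y_p]^U=k[h,u]$, where $h$ is the lower left entry of $x$.
The only color is $\{h=0\}$. Thus $\sF$ and $\sD$ do not depend on $p$.
However, the rational quotient of the color by $B$ is the curve $w^2=-p(u)$,
and this curve is an equivariant birational invariant. The example also shows
that \cite[Conjecture 2]{Lo2}, according to which $k[Y]^U$ determines a smooth
affine $Y$, fails as stated.
\end{example}

\begin{subsec}\label{ss:twisted}
We return to models. Set $\Gamma=\Gal(k/k_0)$. As in \cite{Bo}, write
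$G_0={}_cG_\qs$, where $G_\qs$ is quasi-split and $c$ is a 1-cocycle with
values in $G_\qs/Z(G_\qs)$. Let $g\mapsto{}^sg$ denote the action of
$s\in\Gamma$ defined by $G_\qs$, and choose $B$ and $T$ stable under it.
Lift $c$ to a locally constant map $\ctil\colon\Gamma\to G(k)$ with
$\ctil_1=1$, and put
\[z_{s,t}=\ctil_s\cdot{}^s\ctil_t\cdot\ctil_{st}^{-1}\ \in\ Z(G)(k)\subset T(k).\]

An \emph{$s$-semi-automorphism} of $\LV(Y)$ is a pair $(\psi,\iota)$ as in
\ref{ss:iso} with $Y'=Y$, except that $\psi$ is $s$-semilinear,
$\psi(K_\chi)=K_{s\chi}$, and $\iota(\sD(\alpha))=\sD(s\alpha)$.
A \emph{$z$-twisted action} of $\Gamma$ on $\LV(Y)$ is a family of
$s$-semi-automorphisms $m_s$ such that
\[m_{st}=z_{s,t}\circ m_s\circ m_t\quad\text{for all }s,t\in\Gamma,\]
and such that each element of $\sF$ or $\sD$ is fixed by $m_s$ for all $s$ in
some open subgroup.
\end{subsec}

\begin{theorem}[Theorem \ref{t:model}]\label{t:model'}
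A normal irreducible quasi-projective $G$-variety $Y$ has a $G_0$-equivariant
$k_0$-model if and only if $\LV(Y)$ carries a $z$-twisted action of $\Gamma$
preserving $\CF(Y)$.
\end{theorem}

\begin{remark}
No model of $Y$ is assumed to exist, and for $Y=G/H$ the condition on
$\CF(Y)$ is empty. The theorem reduces descent for a $G$-variety to descent
for a torus torsor over $F$ with marked valuations.

If $G/H$ is spherical, then $\sF\simeq k[\Lambda]$. The condition then says
that the combinatorial invariants are $\Gamma$-stable and that $z$ becomes a
coboundary in the torus with character group $\Lambda$. This is a form of the
criterion of \cite{BG}. If $G/H$ has complexity one, then
$F\simeq k(\mathbb{P}^1)$, and the condition concerns Timashev's combinatorial
data over $\mathbb{P}^1$ \cite[Section 16]{Ti}. In higher complexity $\LV(Y)$
is not a combinatorial object. We do not determine which systems occur.
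\end{remark}

\begin{example}
Let $k_0=\R$, $G=\SL_2$, $G_0=\mathrm{SU}(2)$, and $Y=G$. We may take
$z_{s,s}=-1$ for the complex conjugation $s$. The ring $\sF$ is spanned by the
homogeneous rational functions in two variables $x_1,x_2$, and the colors
correspond to the points of $\mathbb{P}^1$. The antilinear map
$x_1\mapsto x_2$, $x_2\mapsto-x_1$ gives a $z$-twisted action. Here $z$ is not
a coboundary in $T$, so the spherical criterion would give the wrong answer.
The class of $z$ is split by the resulting real form of $F$, the function
field of a conic without real points.
\end{example}

\begin{subsec}
We outline the proof of Theorem \ref{t:unique'}. Using Knop's local structure
theorem \cite{Kn94}, we encode the action of the Lie algebra of $G$ in a tensor
$\theta=\sum\theta_\gamma$ over $\sF$ that satisfies a quadratic equation.
A solution of the linearized equation whose weight is not a simple root is
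determined by a semi-invariant quadratic form on the nilradical of a parabolic
subalgebra. By Richardson's dense orbit theorem, each weight carries at most
one such form up to a scalar. Together with pole estimates along the colors,
this shows that $\theta$ is controlled by a linearly independent set of
weights. The valuations determine the components of these weights up to
constants, and $T$ removes the constants.

The idea of comparing two structures weight by weight comes from the moduli
theory of Alexeev and Brion \cite{AB}. Avdeev and Cupit-Foutou \cite{ACF}
reproved Losev's theorem by showing that a tangent space of that moduli scheme
is multiplicity free, and Proposition \ref{p:key} plays the role of their
result. Our proof uses neither Losev's theorem nor any classification, so it
also gives a new proof in the spherical case.

Sections \ref{s:pre} and \ref{s:colors} attach rational functions to colors.
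Sections \ref{s:equation}--\ref{s:val} study the tensor $\theta$.
Theorems \ref{t:unique'} and \ref{t:model'} are proved in Sections
\ref{s:unique} and \ref{s:model}, respectively.
\end{subsec}

\section{Preliminaries}\label{s:pre}

\begin{subsec}
Until the end of Section \ref{s:unique} all assertions are birational, so we
replace $Y$ by its smooth locus. Passing to a finite cover, we assume that
$G$ is the product of a torus and a simply connected semisimple group $\Gss$.
We write $\fg$ for the Lie algebra of $\Gss$, and we intersect the Lie algebras
of all subgroups with $\fg$. The symbol $(\ ,\ )$ denotes the Killing form and
the induced form on weights. For $\alpha\in S$ we fix an
$\mathfrak{sl}_2$-triple $(e_\alpha,\alpha^\vee,f_\alpha)$.
The algebra $\fg$ acts on $K$ by derivations. A function of $T$-weight $\chi$
lies in $K_\chi$ if and only if it is killed by all $e_\alpha$.

We use the following standard facts; see \cite{KKLV} and \cite{Ti}.
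Every line bundle on $Y$ has a $G$-linearization, unique up to a character of
$G$, and its sections form a rational $G$-module. A section whose divisor is
stable under a connected subgroup is an eigenvector of that subgroup.
\end{subsec}

\begin{subsec}
For a color $D$, let $\eta_D$ be the canonical section of $\sO(D)$. It is a
$B$-eigenvector. For $x\in\fg$ set
\[\ell_D(x)=x\eta_D/\eta_D\in K.\]
This function is regular outside $D$. It does not depend on the linearization
or on the birational model. We have
\begin{equation}\label{e:cocycle}
x\,\ell_D(y)-y\,\ell_D(x)=\ell_D([x,y])\qquad(x,y\in\fg).
\end{equation}
The divisor of $h\in K_\chi\setminus\{0\}$ is $\sum v_D(h)D$ plus a $G$-stable
divisor. The canonical section of a $G$-stable divisor is killed by $\fg$.
Hence
\begin{equation}\label{e:log}
xh/h=\sum_{D\in\sD}v_D(h)\,\ell_D(x).
\end{equation}
The constant $n_\alpha(D):=\ell_D(\alpha^\vee)$ is a nonnegative integer.
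It vanishes if and only if $f_\alpha\eta_D=0$, that is, if and only if
$D\notin\sD(\alpha)$. Taking $x=\alpha^\vee$ in \eqref{e:log}, we get
\begin{equation}\label{e:degree}
\langle\chi,\alpha^\vee\rangle=\sum_{D\in\sD(\alpha)}n_\alpha(D)\,v_D(h).
\end{equation}

For $D,E\in\sD(\alpha)$ put
\[u_{\alpha,D}=\ell_D(f_\alpha)/n_\alpha(D),\qquad
j_\alpha(D,E)=u_{\alpha,D}-u_{\alpha,E}.\]
The function $u_{\alpha,D}$ has $T$-weight $-\alpha$, and by \eqref{e:cocycle}
\begin{equation}\label{e:u}
e_\alpha u_{\alpha,D}=1,\qquad
e_\beta u_{\alpha,D}=0\quad(\beta\in S,\ \beta\ne\alpha).
\end{equation}
It is not regular on $Y$, because the constants are a direct summand of the
$G$-module $k[Y]$. So it has a simple pole along $D$ and no other pole.
Consequently $j_\alpha(D,E)\in K_{-\alpha}$, and for $D\ne E$ its polar
divisor is $D+E$.
\end{subsec}

\begin{lemma}\label{l:invariant}
A valuation $v$ of $K/k$ is $\Gss$-invariant if and only if
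$v(x\varphi)\ge v(\varphi)$ for all $x\in\fg$ and $\varphi\in K$.
In this case $v(\ell_D(x))\ge0$ for all $D$ and $x$.
\end{lemma}

\begin{proof}
Let $M$ be a finite-dimensional $G$-module of sections of a linearized line
bundle. The subspaces $M_\eta=\{\zeta\in M\mid v(\zeta/\eta)\ge0\}$, where
$0\ne\eta\in M$, form a finite chain. Consider the condition $(*)$ that all
these subspaces, for all $M$, are $\Gss$-stable. It is equivalent to
$v(g\eta/\eta)=0$ for all $g\in\Gss(k)$ and all $\eta$. It is also equivalent
to $v(x\eta/\eta)\ge0$ for all $x\in\fg$ and all $\eta$. Every rational
function is a quotient of two sections, so $(*)$ implies all three properties
in the lemma.

If $v$ is invariant, then $\Gss$ permutes the members of each chain, whence
$(*)$. If $v(x\varphi)\ge v(\varphi)$ always holds, choose $\eta_0$ with
$M_{\eta_0}=M$ and put $\varphi=\eta/\eta_0$. Then
$x\eta/\eta=x\varphi/\varphi+x\eta_0/\eta_0$ has nonnegative valuation,
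whence $(*)$ again.
\end{proof}

\section{Colors moved by a simple root}\label{s:colors}

\begin{subsec}
Let $Y'$ be a second smooth irreducible $G$-variety. We fix an isomorphism
$\LV(Y)\to\LV(Y')$ and use it to identify the two systems. A prime marks an
object constructed from $Y'$. Thus $j_\alpha(D,E)$ and $j'_\alpha(D,E)$ both
lie in $K_{-\alpha}$. Set
\[\Sigma_1=\{\alpha\in S\mid \sD(\alpha)\text{ has at least two elements}\},
\qquad F_\alpha=K^{P_\alpha}.\]
The field $F_\alpha$ is the kernel of the derivation
$f_\alpha\colon F\to K_{-\alpha}$. By \eqref{e:log}, an element $h\in F^\times$
lies in $F_\alpha$ if and only if $v_D(h)=0$ for all $D\in\sD(\alpha)$.
In particular, $F'_\alpha=F_\alpha$.

The next lemma extends Luna's division of the simple roots of a spherical
variety into types \cite{Lu}.
\end{subsec}

\begin{lemma}\label{l:rank-one}
Let $\alpha\in S$.
\begin{enumerate}
\item[(a)] We have $n'_\alpha=n_\alpha$.
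\item[(b)] If $\sD(\alpha)=\{D\}$ and
$f_\alpha u_{\alpha,D}+u_{\alpha,D}^2\ne0$, then $n_\alpha(D)=2$.
\item[(c)] If $\alpha\in\Sigma_1$, then $j'_\alpha=r_\alpha j_\alpha$ for some
$r_\alpha\in F_\alpha^\times$.
\item[(d)] If $\sD(\alpha)$ has at least three elements, then the $v_D$ with
$D\in\sD(\alpha)$ are distinct.
\item[(e)] If $\alpha\in\Sigma_1$ and $D\in\sD(\alpha)$, then
$\sD(\beta)\ne\{D\}$ for all $\beta\in S$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{One color.} Let $\sD(\alpha)=\{D\}$, $u=u_{\alpha,D}$, and
$n=n_\alpha(D)$. By \eqref{e:u}, the function
\[w=f_\alpha u+u^2=f_\alpha^2\eta_D/(n\eta_D)-(n-1)u^2\]
lies in $K_{-2\alpha}$. If $n=1$, then $f_\alpha^2\eta_D=0$ and $w=0$.
If $n\ge2$, then $v_D(w)=-2$. Applying \eqref{e:degree} to $w$ on $Y$ and on
$Y'$, we get $n_\alpha(D)=n'_\alpha(D)=2$. This proves (b), and by symmetry it
proves (a) in this case.

\emph{Two colors.} Let $\sD(\alpha)=\{D,E\}$. Then \eqref{e:degree} for
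$j_\alpha(D,E)$ gives $n_\alpha(D)=n_\alpha(E)=1$, and likewise for $Y'$.
Clearly $j'_\alpha=r_\alpha j_\alpha$ for some $r_\alpha\in F^\times$.

\emph{At least three colors.} For distinct $D_1,D_2,D_3\in\sD(\alpha)$, the
function $j_\alpha(D_1,D_3)/j_\alpha(D_2,D_3)\in F$ has a pole along $D_1$ and
a zero along $D_2$. So the $v_D$ with $D\in\sD(\alpha)$ restrict to
nontrivial, pairwise inequivalent valuations of $F/F_\alpha$. This proves (d).
By Rosenlicht's theorem, the transcendence degree of $F/F_\alpha$ is at most
$\dim P_\alpha/B=1$. Hence $F$ is the function field of a smooth projective
curve $C$ over $F_\alpha$, and $\sD(\alpha)$ injects into the set of closed
points of $C$.

The nonzero derivation $f_\alpha$ induces an isomorphism
$\Omega_{F/F_\alpha}\to K_{-\alpha}$. It preserves each local ring
$\sO_{Y,D}$. So the image of a regular differential on $C$ has no pole along
any $D\in\sD(\alpha)$, and it is zero by \eqref{e:degree}.
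Thus $C$ has genus 0, and its divisors of degree 0 are principal.
Given distinct $D,E\in\sD(\alpha)$, choose $h\in F^\times$ whose divisor on
$C$ has support $\{D,E\}$. By \eqref{e:degree} and \eqref{e:log},
\[n_\alpha(D)v_D(h)+n_\alpha(E)v_E(h)=0,\qquad
f_\alpha h/h=n_\alpha(D)v_D(h)\,j_\alpha(D,E).\]
The same formulas hold on $Y'$ with the same $h$. The first shows that
$n'_\alpha$ is proportional to $n_\alpha$. Applying \eqref{e:degree} to a
nonzero element of $K_{-\alpha}$, we get $n'_\alpha=n_\alpha$. The derivations
$F\to K_{-\alpha}$ defined by $f_\alpha$ on $Y'$ and on $Y$ are nonzero and
$F_\alpha$-linear, so they differ by a factor $r_\alpha\in F^\times$.
The second formula gives $j'_\alpha=r_\alpha j_\alpha$.

In the last two cases, $j_\alpha(D,E)$ and $j'_\alpha(D,E)$ both have a simple
pole along $D$. So $v_D(r_\alpha)=0$ for all $D\in\sD(\alpha)$, which
completes (c).

Finally, suppose that $\sD(\beta)=\{D\}$ in (e). Then $\beta\ne\alpha$.
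Applying \eqref{e:degree} to $\beta$ and $j_\alpha(D,E)$ with $E\ne D$, we get
$\langle\alpha,\beta^\vee\rangle=n_\beta(D)>0$, which is impossible.
\end{proof}

\section{The structure equation}\label{s:equation}

\begin{subsec}
Let $S^p=\{\alpha\in S\mid\sD(\alpha)=\emptyset\}$. Let $P=LP_u\supset B$ be
the corresponding parabolic subgroup, with $T\subset L$, and let $P^-$ be the
opposite one. Write
\[\fg=\fn\oplus\fl\oplus\fu,\qquad \fp=\fl\oplus\fu,\]
where $\fu$ and $\fn$ are the Lie algebras of the unipotent radicals of $P$
and $P^-$. Every $B$-stable divisor is $P$-stable. So $P$ acts on each
$K_\chi$ by a character, and $\Lambda$ is orthogonal to $S^p$.

An effective divisor $\Delta=\sum N_DD$ supported on colors is called
\emph{regular} if it has a component in $\sD(\alpha)$ for each
$\alpha\notin S^p$. Fix such a $\Delta$ and put $\ell=\sum N_D\ell_D$.
Let $\lambda\in\fg^*$ vanish on all root vectors and satisfy
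$\lambda(\alpha^\vee)=\sum N_Dn_\alpha(D)$ for $\alpha\in S$. Then
\begin{equation}\label{e:P}
\ell|_\fp=\lambda|_\fp,\qquad p\cdot\ell(x)=\ell(\Ad(p)x)\quad(p\in P(k)).
\end{equation}
The form $\lambda$ is $L$-invariant, and $(\lambda,\mu)>0$ for every root
$\mu$ of $\fu$. We use the same $\Delta$ for $Y'$.
By Lemma \ref{l:rank-one}(a), $\lambda'=\lambda$.

Let $\ell_1,\dots,\ell_N$ be the values of $\ell$ on a basis of $\fn$.
The following lemma is Knop's local structure theorem \cite[Section 2]{Kn94}
in the form that we need.
\end{subsec}

\begin{lemma}\label{l:local}
The ring $\sK=\sF[\ell_1,\dots,\ell_N]$ is a polynomial ring over $\sF$.
It is $\fg$-stable and has fraction field $K$. The group $P_u$ acts simply
transitively on the spectrum of $k[\ell_1,\dots,\ell_N]$.
\end{lemma}

\begin{proof}
By \eqref{e:P}, $\ell$ defines a $P$-equivariant morphism
$Y\setminus\Delta\to\lambda+\fp^\perp$. The group $P_u$ acts simply
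transitively on the target, because $(\lambda,\mu)\ne0$ for all roots $\mu$ of
$\fu$. Hence $Y\setminus\Delta$ is the product of $P_u$ and a fibre, and
$K=K^{P_u}(\ell_1,\dots,\ell_N)$ with algebraically independent $\ell_i$.

Let $\varphi\in K^{P_u}$. Write it as a quotient of sections of a linearized
line bundle, and let $M$ be the module of all sections. The nonzero
$P_u$-module $\{\eta\in M\mid\varphi\eta\in M\}$ has a nonzero invariant.
So $\varphi$ is a quotient of elements of $M^{P_u}$. Every $B$-eigensection is
a $P$-eigensection, so the $L$-module $M^{P_u}$ is spanned by
$B$-eigensections. Thus $K^{P_u}$ is the fraction field of $\sF$.

Finally, $\sK$ is a rational $B$-module. Let $V\subset\sK$ be a
finite-dimensional submodule. The ideal
$\{\varphi\in\sK\mid\varphi\cdot\fg V\subset\sK\}$ is nonzero and $B$-stable.
It contains a $B$-eigenvector, which is a unit. So $\fg V\subset\sK$.
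\end{proof}

\begin{subsec}
Let $\ve\colon\sK\to\sF$ be the $\sF$-algebra homomorphism that kills
$\ell(\fn)$. It is $L$-equivariant. The maps
$\varphi\mapsto\ve(p\cdot\varphi)$ with $p\in P_u(k)$ are exactly the
evaluations of polynomials at the points of $k^N$.
For $x,y\in\fn$ and $h\in\sF$ put
\[b(x,y)=\ve(x\,\ell(y)),\qquad \xi(x)h=\ve(xh).\]
The form $b$ is symmetric by \eqref{e:cocycle}, and $\xi(x)$ is a derivation
of $\sF$. The pairing $\lambda([\ ,\ ])$ between $\fu$ and $\fn$ is perfect.
So we can define $A\colon\fn\to\sF\otimes_k\fu$ by
\[\lambda([A(x),y])=-b(x,y).\]
We call $\theta=(A,\xi)$ the \emph{structure tensor} of $Y$.
\end{subsec}

\begin{lemma}\label{l:recover}
If $\theta=\theta'$, then the identity of $\sF$ extends to a $G$-equivariant
isomorphism $K\to K'$.
\end{lemma}

\begin{proof}
Identify $\sK$ with $\sK'$ over $\sF$ by $\ell_i\mapsto\ell_i'$.
By \eqref{e:P} this identifies the two actions of $P$. For $x\in\fg$, let
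$\delta(x)$ be the difference of the two derivations defined by $x$.
It vanishes for $x\in\fp$. For $x\in\fn$, the map $\ve\circ\delta(x)$ vanishes
on $\sF$ and on the $\ell_i$, hence on $\sK$. Therefore
\[\ve(p\cdot\delta(x)\varphi)=\ve\big(\delta(\Ad(p)x)(p\cdot\varphi)\big)=0\]
for all $x\in\fg$, $\varphi\in\sK$, and $p\in P_u(k)$. Thus $\delta=0$.
The resulting birational map commutes with $T$ and $\fg$. In characteristic 0
this implies that the closure of its graph is $G$-stable.
\end{proof}

\begin{subsec}
Write $w=w_-+w_0+w_+$ for the components of $w\in\sF\otimes\fg$ along
$\fn,\fl,\fu$. Extend $A$, $\xi$, and the bracket of $\fg$ linearly over
$\sF$. Elements of $\sF\otimes\fg$ act on $\sK$ as derivations, and those of
$\sF\otimes\fl$ preserve $\sF$.
\end{subsec}

\begin{proposition}
For $x,y\in\fn$ put $R=[x,A(y)]-[y,A(x)]$. Then
\begin{align}
A([x,y])-R_+&=[A(x),A(y)]+\xi(x)A(y)-\xi(y)A(x)-A(R_-),\label{e:E1}\\
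\xi([x,y])+R_0&=[\xi(x),\xi(y)]-\xi(R_-).\label{e:E2}
\end{align}
Here $\xi(x)$ acts on the coefficients of $A(y)$, and \eqref{e:E2} is an
equality of derivations of $\sF$.
\end{proposition}

\begin{proof}
Let $I=\ker\ve$. For $w\in\sF\otimes\fg$ and $y\in\fn$, formula \eqref{e:P}
gives
\[\ve(w\,\ell(y))=\lambda([w_+-A(w_-),y]).\]
So $w$ preserves $I$ if and only if $w_+=A(w_-)$. It then induces the
derivation $\xi(w_-)+w_0$ on $\sK/I=\sF$.

In particular, $x+A(x)$ and $y+A(y)$ preserve $I$ and induce $\xi(x)$ and
$\xi(y)$. Up to a derivation with values in $I$, their commutator is
\[w=[x,y]+R+[A(x),A(y)]+\xi(x)A(y)-\xi(y)A(x).\]
Hence $w_+=A(w_-)$ and $\xi(w_-)+w_0=[\xi(x),\xi(y)]$.
Since $w_-=[x,y]+R_-$ and $w_0=R_0$, these are the two equations.
\end{proof}

\begin{subsec}
For a weight $\gamma$, let $\sC_\gamma$ be the $F$-space of pairs $(A,\xi)$ of
$L$-equivariant linear maps
\[A\colon\fn\to K_{-\gamma}\otimes_k\fu,\qquad
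\xi\colon\fn\to\Der_k(\sF)_{-\gamma}\]
such that $\lambda([A(x),y])$ is symmetric. Here $\Der_k(\sF)_{-\gamma}$
consists of the derivations of degree $-\gamma$. By $T$-equivariance, $A$ maps
$\fg_{-\mu}$ to $K_{-\gamma}\otimes\fg_{\gamma-\mu}$, and $\xi$ vanishes on all
root spaces other than $\fg_{-\gamma}$. So $\sC_\gamma=0$ unless $\gamma$ lies
in $\Lambda$ and is a root of $\fu$ or a sum of two such roots.
The structure tensor is a finite sum $\theta=\sum\theta_\gamma$ with
$\theta_\gamma=(A_\gamma,\xi_\gamma)\in\sC_\gamma$.

The left-hand sides of \eqref{e:E1} and \eqref{e:E2} define an $F$-linear
operator $d=(d_1,d_2)$ on pairs $(A,\xi)$, and $d_1$ involves only $A$.
The right-hand sides have the form $Q(\theta,\theta)$ for an evident
$k$-bilinear map $Q$. Both $d$ and $Q$ depend only on $\sF$ and $P$, and they
respect degrees. We obtain the \emph{structure equation}
\begin{equation}\label{e:MC}
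d\theta_\gamma=\sum_{\gamma_1+\gamma_2=\gamma}
Q(\theta_{\gamma_1},\theta_{\gamma_2}).
\end{equation}
Only weights of smaller height than $\gamma$ contribute on the right.
\end{subsec}

\begin{subsec}\label{ss:Richardson}
By Richardson's theorem \cite{Ri}, $P^-$ has a dense orbit in $\fn$.
Hence a $P^-$-semi-invariant rational function on $\fn$ is determined by its
weight up to a scalar. The irreducible factors of a semi-invariant polynomial
are semi-invariant. By unique factorization, the weights of non-proportional
irreducible semi-invariants are linearly independent.

Let $S^\circ$ be the set of weights of linear semi-invariants, and $\Sigma_3$
the set of weights of irreducible quadratic semi-invariants.
Let $\sQ_\gamma$ be the space of semi-invariant quadratic forms of weight
$\gamma$. Then $S^\circ\sqcup\Sigma_3$ is linearly independent,
$\dim\sQ_\gamma\le1$, and
\[\sQ_\gamma\ne0\iff\gamma\in\Sigma_3\cup(S^\circ+S^\circ).\]

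A non-simple root $\mu$ of $\fu$ is a sum of two positive roots. Therefore
\begin{equation}\label{e:nonsimple}
\fg_{-\mu}\subset[\fn,\fn]\quad\text{or}\quad
\fg_{-\mu}\subset[[\fl,\fl],\fn].
\end{equation}
It follows that $S^\circ$ is the set of simple roots orthogonal to $S^p$,
the semi-invariants being $x\mapsto(e_\alpha,x)$.
Since $\Sigma_1\subset\Lambda$, we have $\Sigma_1\subset S^\circ$.
\end{subsec}

\begin{proposition}\label{p:key}
Let $(A,\xi)\in\sC_\gamma$, and put $q_A(x)=(A(x),x)$ for $x\in\fn$.
\begin{enumerate}
\item[(a)] If $q_A=0$, then $A=0$. If $d_1A=0$, then
$q_A\in K_{-\gamma}\otimes_k\sQ_\gamma$.
\item[(b)] If $\gamma\notin S$, then $\xi$ vanishes on every root space not
contained in $[\fn,\fn]$.
\item[(c)] If $\gamma\notin S$, then $(A,\xi)\mapsto q_A$ embeds the kernel of
$d$ on $\sC_\gamma$ into $K_{-\gamma}\otimes_k\sQ_\gamma$.
In particular, this kernel has dimension at most one over $F$.
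\end{enumerate}
\end{proposition}

\begin{proof}
For root vectors $x\in\fg_{-\mu}$ and $y\in\fg_{-\nu}$ in $\fn$, the symmetry
condition reads
\[(\lambda,\nu)\,(A(x),y)=(\lambda,\mu)\,(A(y),x).\]
If $q_A=0$, then also $(A(x),y)=-(A(y),x)$. Since $(\lambda,\mu+\nu)>0$,
this forces $A=0$.

Suppose that $d_1A=0$. For $x,y\in\fn$, invariance of the Killing form gives
\[(A([x,y]),y)=([x,A(y)],y)-([y,A(x)],y)=-(A(y),[x,y]).\]
So the derivative of $q_A$ at $y$ in the direction $[x,y]$ vanishes.
Thus $q_A$ is invariant under the unipotent radical of $P^-$.
It is $L$-semi-invariant of weight $\gamma$ because $A$ is $L$-equivariant.
This proves (a).

The algebra $[\fl,\fl]$ acts trivially on $\sF$, so $\xi$ kills
$[[\fl,\fl],\fn]$. Now (b) follows from \eqref{e:nonsimple}.
If $A=0$ and $d_2(A,\xi)=0$, then $\xi$ kills $[\fn,\fn]$.
So (c) follows from (a) and (b).
\end{proof}

\section{Weights of the structure tensor}\label{s:weights}

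\begin{subsec}
We first compute the components of height one and two.
For $\alpha\in S\setminus S^p$ put
\[u_\alpha=\ell(f_\alpha)/\lambda(\alpha^\vee),\qquad
\partial_\alpha=\xi(f_\alpha).\]
The function $u_\alpha$ is a convex combination of the $u_{\alpha,D}$, with
the same coefficients for $Y$ and $Y'$. It satisfies \eqref{e:u}.
For $h\in K_\chi\setminus\{0\}$, the function
$f_\alpha h-\langle\chi,\alpha^\vee\rangle u_\alpha h$ is killed by all
$e_\beta$, so it is fixed by $\ve$. With \eqref{e:log} and \eqref{e:degree}
this gives
\begin{equation}\label{e:partial}
\partial_\alpha h=f_\alpha h-\langle\chi,\alpha^\vee\rangle u_\alpha h
=h\sum_{D\in\sD(\alpha)}n_\alpha(D)v_D(h)\,(u_{\alpha,D}-u_\alpha).
\end{equation}
Note that $A_\alpha=0$. Hence $\theta_\alpha=0$ for
$\alpha\in S\setminus\Sigma_1$. For $\alpha\in\Sigma_1$ we have
$\partial'_\alpha=r_\alpha\partial_\alpha$ by Lemma \ref{l:rank-one}(c), and
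$\partial_\alpha r_\alpha=0$.

For $\alpha,\beta\in S\setminus S^p$ put
$p_\alpha=-\langle\beta,\alpha^\vee\rangle$,
$p_\beta=-\langle\alpha,\beta^\vee\rangle$, and
\[
w_{\alpha\beta}=
\begin{cases}
f_\alpha u_\alpha+u_\alpha^2&\text{if }\alpha=\beta,\\
f_\alpha u_\beta+f_\beta u_\alpha&\text{if }(\alpha,\beta)=0,\\
p_\alpha^{-1}f_\alpha u_\beta+p_\beta^{-1}f_\beta u_\alpha-u_\alpha u_\beta
&\text{if }(\alpha,\beta)<0.
\end{cases}
\]
By \eqref{e:u}, we have $e_\alpha f_\alpha u_\beta=p_\alpha u_\beta$, and
$f_\alpha u_\beta$ is killed by the other simple root vectors.
It follows that $w_{\alpha\beta}\in K_{-\alpha-\beta}$.
Applying $\ve$, we see that $w_{\alpha\beta}$ is $b(f_\alpha,f_\beta)$ times a
positive rational number that depends only on $\lambda,\alpha,\beta$.
So $A_{\alpha+\beta}$ is $w_{\alpha\beta}$ times a nonzero linear map
$\fn\to\fu$, which is the same for $Y$ and $Y'$.

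Replace $\Delta$ by another regular divisor. Then $u_\alpha$ changes to
$u_\alpha+i_\alpha$, where $i_\alpha$ is a $\Q$-linear combination of the
$j_\alpha(D,E)$, with the same coefficients for $Y$ and $Y'$.
By \eqref{e:partial}, $w_{\alpha\beta}$ changes in the three cases by
\begin{equation}\label{e:change}
\partial_\alpha i_\alpha+i_\alpha^2,\qquad
\partial_\alpha i_\beta+\partial_\beta i_\alpha,\qquad
p_\alpha^{-1}\partial_\alpha i_\beta+p_\beta^{-1}\partial_\beta i_\alpha
-i_\alpha i_\beta.
\end{equation}
\end{subsec}

\begin{lemma}\label{l:two}
Let $\alpha\in\Sigma_1$ and $\beta\in S\setminus S^p$.
\begin{enumerate}
\item[(a)] If $\beta\notin\Sigma_1$ and $w_{\alpha\beta}\ne0$, then
$(\alpha+\beta,\alpha)\le0$.
\item[(b)] We have $\theta'_\alpha=r_\alpha\theta_\alpha$ and
$\theta'_{2\alpha}=r_\alpha^2\theta_{2\alpha}$.
\item[(c)] If $\beta\in\Sigma_1$ and $r_\alpha=r_\beta=1$, then
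$A'_{\alpha+\beta}=A_{\alpha+\beta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the three cases, let $w\in K_{-\gamma}$ be, respectively,
\[w_{\alpha\beta},\qquad w'_{\alpha\alpha}-r_\alpha^2w_{\alpha\alpha},\qquad
w'_{\alpha\beta}-w_{\alpha\beta}.\]
By \eqref{e:change}, $w$ does not depend on $\Delta$. In (a) this holds because
$i_\beta=0$ and $\partial_\beta=0$. In (b) it holds because
$i'_\alpha=r_\alpha i_\alpha$, $\partial'_\alpha=r_\alpha\partial_\alpha$, and
$\partial_\alpha r_\alpha=0$. In (c) the changes for $Y$ and $Y'$ are equal.

Let $D\in\sD(\alpha)$. By Lemma \ref{l:rank-one}(e), some regular divisor does
not contain $D$. Computing $w$ with this divisor, and recalling that
$v_D(r_\alpha)=0$, we get $v_D(w)\ge0$. If $w\ne0$, then \eqref{e:degree}
gives $(\gamma,\alpha)\le0$. This proves (a), and it proves $w=0$ in (b).
In (c), $w\ne0$ would also give $(\gamma,\beta)\le0$, hence
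$(\gamma,\gamma)\le0$. So $w=0$.
\end{proof}

\begin{subsec}
Let $\Sigma_2$ be the set of sums $\alpha+\beta$, where
$\alpha,\beta\in S^\circ$ are not both in $\Sigma_1$ and at least one of
$w_{\alpha\beta}$, $w'_{\alpha\beta}$ is nonzero. We allow $\alpha=\beta$. Put
\[\Sigma=\Sigma_1\sqcup\Sigma_2\sqcup\Sigma_3,\qquad
\Sigma_Y=\Sigma_1\cup\{\sigma\in\Sigma\mid\theta_\sigma\ne0\}.\]
Both $\Sigma_2$ and $\Sigma_Y$ are contained in $\Lambda$.
\end{subsec}

\begin{proposition}\label{p:indep}
The set $\Sigma$ is linearly independent.
\end{proposition}

\begin{proof}
The set $\Sigma_1\cup\Sigma_2$ lies in the span of $S^\circ$, so by
\ref{ss:Richardson} it suffices to treat this set. It lies in an open
half-space. It is therefore enough to show that $(\sigma,\tau)\le0$ for
distinct $\sigma,\tau\in\Sigma_1\cup\Sigma_2$. This is clear unless some simple
root $\alpha$ occurs in both. If one of them equals $\alpha$, we apply
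Lemma \ref{l:two}(a) to $Y$ or $Y'$. So let $\sigma=\alpha+\beta$ and
$\tau=\alpha+\beta_1$ lie in $\Sigma_2$, with $\beta\ne\beta_1$.
Up to exchanging $\sigma$ and $\tau$ there are three cases. In each, after
exchanging $Y$ and $Y'$ if necessary, we assume $w_{\alpha\beta}\ne0$.

\emph{Case 1: $(\alpha,\beta)=0$.} By Lemma \ref{l:two}(a), neither $\alpha$
nor $\beta$ lies in $\Sigma_1$. Write $\sD(\alpha)=\{D\}$ and
$\sD(\beta)=\{E\}$. If $D\ne E$, then $\ell_D(f_\beta)=\ell_E(f_\alpha)=0$.
Then \eqref{e:cocycle} gives $f_\beta u_\alpha=f_\alpha u_\beta=0$, contrary to
$w_{\alpha\beta}\ne0$. So $D=E$. By \eqref{e:degree}, $\alpha^\vee$ and
$\beta^\vee$ are positively proportional on $\Lambda$.
Since $\beta$ does not occur in $\tau$, we have $(\tau,\beta)\le0$.
Hence $(\tau,\alpha)\le0$ and $(\tau,\sigma)\le0$.

\emph{Case 2: $\beta=\alpha$ and $(\alpha,\beta_1)<0$.}
Here $\alpha\notin\Sigma_1$. By Lemma \ref{l:rank-one}(b) and
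\eqref{e:degree}, the integer $\langle\tau,\alpha^\vee\rangle$ is even.
It is at most 1, hence at most 0.

\emph{Case 3: $(\alpha,\beta)<0$ and $(\alpha,\beta_1)<0$.}
Both numbers are at most $-\frac12(\alpha,\alpha)$.
So $(\sigma,\tau)\le(\beta,\beta_1)\le0$.
\end{proof}

\begin{proposition}\label{p:support}
If $\theta_\gamma\ne0$, then $\gamma\in\N\Sigma_Y$.
For $\sigma\in\Sigma\setminus\Sigma_1$, the elements $\theta_\sigma$ and
$\theta'_\sigma$ are linearly dependent over $F$.
\end{proposition}

\begin{proof}
Suppose that $\gamma\notin\N\Sigma_Y$ has minimal height with
$\theta_\gamma\ne0$. Then $d\theta_\gamma=0$ by \eqref{e:MC}, and
$\gamma\notin S$ by \eqref{e:partial}. Proposition \ref{p:key}(c) gives
$A_\gamma\ne0$ and $\sQ_\gamma\ne0$. So either $\gamma\in\Sigma_3$, or
$\gamma=\alpha+\beta$ with $\alpha,\beta\in S^\circ$ and
$w_{\alpha\beta}\ne0$. Hence $\gamma\in\Sigma_Y$ or
$\gamma\in\Sigma_1+\Sigma_1$, a contradiction.

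The same holds for $Y'$. By Proposition \ref{p:indep}, no element of $\Sigma$
is a sum of two nonzero elements of $\N\Sigma$. So
$d\theta_\sigma=d\theta'_\sigma=0$ for $\sigma\in\Sigma$, and
Proposition \ref{p:key}(c) gives the second assertion.
\end{proof}

\section{Invariant valuations}\label{s:val}

\begin{subsec}
So far we have not used the equality $\sV=\sV'$. Call a homomorphism
$v\colon\sF^\times\to\Q$ \emph{admissible} if its restriction to $F^\times$ is
a geometric valuation of $F$. Put $v(0)=\infty$. Every geometric valuation of
$F$ has an admissible extension, because $\sF^\times\simeq F^\times\times\Lambda$.

Let $v$ be admissible. For a homogeneous $k$-derivation $\partial$ of $\sF$ put
\[v(\partial)=\inf_{h\in\sF^\times}v(\partial h/h).\]
If $\partial\ne0$, this is a rational number. Indeed, $v(\sF^\times)$ is
discrete and $h\mapsto\partial h/h$ is a homomorphism. The group $\sF^\times$
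is generated by finitely many elements together with the units of the
valuation ring $\sO\subset F$. Finally, $\sO$ is essentially of finite type
over $k$, so $\partial\sO$ lies in a finitely generated $\sO$-module.

For a tensor whose coefficients are homogeneous elements or derivations of
$\sF$, we define $v$ as the minimum over its coefficients in bases of weight
vectors. Inspection of \eqref{e:E1} and \eqref{e:E2} gives
\begin{equation}\label{e:vQ}
v(Q(\theta_{\gamma_1},\theta_{\gamma_2}))\ge
v(\theta_{\gamma_1})+v(\theta_{\gamma_2}).
\end{equation}
Let $\rho$ be a $\Q$-valued linear form on the character group of $T$.
Define $v_\rho(h)=\rho(\chi)$ for $h\in K_\chi\setminus\{0\}$.
Then $v+v_\rho$ is admissible, and
\begin{equation}\label{e:shift}
(v+v_\rho)(\theta_\gamma)=v(\theta_\gamma)-\rho(\gamma).
\end{equation}
The shape of $\sV$ was determined by Knop \cite{Kn93}. We need inequalities
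for it in terms of $\theta$.
\end{subsec}

\begin{proposition}\label{p:val}
An admissible $v$ lies in $\sV$ if and only if $v(\theta_\gamma)\ge0$ for all
$\gamma$. In this case $v(j_\alpha(D,E))\ge0$ for all $\alpha$, $D$, $E$.
\end{proposition}

\begin{proof}
Suppose that $v$ is the restriction of a $G$-invariant valuation, also denoted
by $v$. By Lemma \ref{l:invariant}, $v$ is nonnegative on the $j_\alpha(D,E)$
and on the $\ell_i$, and the elements of $\fg$ do not decrease $v$.
By Lemma \ref{l:local}, the $\sF$-linear derivations $\partial/\partial\ell_i$
are $k[\ell_1,\dots,\ell_N]$-linear combinations of elements of $\fu$.
So they do not decrease $v$ either. Taylor's formula
\[\ve(\varphi)=\sum_{J\in\N^N}\frac{(-\ell)^J}{J!}\,
\frac{\partial^{|J|}\varphi}{\partial\ell^J}\]
now gives $v(\ve(\varphi))\ge v(\varphi)$ for $\varphi\in\sK$.
By the definitions of $b$ and $\xi$, we get $v(\theta_\gamma)\ge0$.

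Conversely, suppose that all $v(\theta_\gamma)\ge0$. Extend $v$ to $\sK$ by
\[v\Big(\sum h_{\chi,J}\,\ell^J\Big)=\min v(h_{\chi,J})
\qquad(h_{\chi,J}\in K_\chi),\]
and then to $K$. This is a monomial extension, with rational weights, of a
geometric valuation of $F$ to a purely transcendental extension. So it is
geometric. It is $P$-invariant by \eqref{e:P}, and
\[v(\varphi)=\min_{p\in P_u(k)}v(\ve(p\cdot\varphi))\qquad(\varphi\in\sK).\]
For $x\in\fg$, the inequality $v(\ve(x\varphi))\ge v(\varphi)$ holds when
$\varphi\in\sF^\times$ or $\varphi=\ell_i$. For $x\in\fn$ this is the
hypothesis, and for $x\in\fp$ it is clear. By the Leibniz rule it holds on all
of $\sK$. Hence, for $p\in P_u(k)$,
\[v(\ve(p\cdot x\varphi))=v\big(\ve((\Ad(p)x)(p\cdot\varphi))\big)
\ge v(p\cdot\varphi)=v(\varphi).\]
So $v(x\varphi)\ge v(\varphi)$ on $\sK$, and therefore on $K$.
By Lemma \ref{l:invariant}, $v$ is $\Gss$-invariant. It is also $T$-invariant,
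hence $G$-invariant.
\end{proof}

\begin{proposition}\label{p:constant}
For $\alpha\in\Sigma_1$ we have $r_\alpha\in k^\times$.
For $\sigma\in\Sigma\setminus\Sigma_1$ we have
$\theta'_\sigma=r_\sigma\theta_\sigma$ for some $r_\sigma\in k^\times$.
\end{proposition}

\begin{proof}
Fix $\sigma\in\Sigma$. For admissible $v$ put
\[\nu(v)=\min_{n\ge1}\ \tfrac1n\,v(\theta_{n\sigma})\ \in\ \Q\cup\{\infty\},\]
and define $\nu'(v)$ similarly. We claim that $\nu=\nu'$.

Suppose that $\nu(v)\ge0$. By Proposition \ref{p:indep}, we can choose $\rho$
with $\rho(\sigma)=0$ and with $\rho$ as negative as we wish on
$\Sigma\setminus\{\sigma\}$. By Proposition \ref{p:support} and
\eqref{e:shift}, we can thus make $v+v_\rho$ nonnegative on all
$\theta_\gamma$. Proposition \ref{p:val} gives $v+v_\rho\in\sV=\sV'$.
Since $\rho(\sigma)=0$, the same proposition gives $\nu'(v)\ge0$.
If $\sigma\in\Sigma_1$, it also gives $v(j_\sigma(D,E))\ge0$.

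By symmetry, $\nu(v)\ge0$ if and only if $\nu'(v)\ge0$. Adding an arbitrary
$v_\rho$ to $v$ lowers both numbers by $\rho(\sigma)$, so $\nu=\nu'$.
In the same way we get $\nu(v)\le v(j_\sigma(D,E))<\infty$ when
$\sigma\in\Sigma_1$ and $D\ne E$.

Let $\sigma=\alpha\in\Sigma_1$. For $n\ge3$ we have $\sC_{n\alpha}=0$.
So Lemma \ref{l:two}(b) gives $\nu'(v)=\nu(v)+v(r_\alpha)$. Hence
$v(r_\alpha)=0$ for every geometric valuation $v$ of $F$, and
$r_\alpha\in k^\times$.

Let $\sigma\notin\Sigma_1$, and choose $0\ne q\in\sQ_\sigma$. For $n\ge2$, the
semi-invariants of weight $n\sigma$ are the multiples of $q^n$, so
$\sQ_{n\sigma}=0$. By Proposition \ref{p:key}(a), $d_1$ is injective on the
first components of elements of $\sC_{n\sigma}$. There it is obtained from a
linear map of finite-dimensional $k$-spaces by tensoring with $K_{-n\sigma}$.
It therefore has a left inverse with coefficients in $k$, and
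$v(A_{n\sigma})\ge v(d\theta_{n\sigma})$. The formula for $d_2$ and
Proposition \ref{p:key}(b) then give the same bound for $\xi_{n\sigma}$.
Now \eqref{e:MC}, \eqref{e:vQ}, and Propositions \ref{p:indep} and
\ref{p:support} yield
\[v(\theta_{n\sigma})\ge\min_{0<i<n}
\big(v(\theta_{i\sigma})+v(\theta_{(n-i)\sigma})\big).\]
By induction, $\nu(v)=v(\theta_\sigma)$. The same holds for $Y'$, so
$v(\theta_\sigma)=v(\theta'_\sigma)$ for all admissible $v$.
If one of these two tensors vanishes, so does the other, and we take
$r_\sigma=1$. Otherwise $\theta'_\sigma=r_\sigma\theta_\sigma$ with
$r_\sigma\in F^\times$, by Proposition \ref{p:support}.
Then $v(r_\sigma)=0$ for all $v$, so $r_\sigma\in k^\times$.
\end{proof}

\section{Uniqueness of a variety with a given Luna--Vust system}\label{s:unique}

We call an isomorphism of Luna--Vust systems \emph{realizable} if it is
induced by a $G$-equivariant isomorphism of function fields over $k$.
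Part (c) below is needed for descent. It is close to Knop's description of
central automorphisms by a root lattice \cite{Kn96}.

\begin{theorem}\label{t:unique}
Let $Y$ and $Y'$ be normal irreducible $G$-varieties.
\begin{enumerate}
\item[(a)] For every isomorphism $m\colon\LV(Y)\to\LV(Y')$ there exists
$a\in T(k)$ such that $m\circ a$ is realizable.
\item[(b)] A realizable isomorphism has only one realization.
\item[(c)] There is a linearly independent set $\Sigma_Y\subset\Lambda$ with
the following two properties. An element $a\in T(k)$ defines a realizable
automorphism of $\LV(Y)$ if and only if $\sigma(a)=1$ for all
$\sigma\in\Sigma_Y$. We have $v_\rho\in\sV$ if and only if
$\rho(\sigma)\le0$ for all $\sigma\in\Sigma_Y$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Identify the two systems by $m$. Replacing $m$ by $m\circ a$ multiplies
$\theta'_\gamma$ by $\gamma(a)$ and $j'_\alpha$ by $\alpha(a)$, and it does not
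change $\Sigma$. By Propositions \ref{p:indep} and \ref{p:constant}, we may
therefore assume that $r_\sigma=1$ for all $\sigma\in\Sigma$.
We show that $m$ is then realizable.

Suppose that $\theta\ne\theta'$, and let $\gamma$ have minimal height with
$\theta_\gamma\ne\theta'_\gamma$. Then $\gamma\notin\Sigma$ and
$\gamma\notin S$. By \eqref{e:MC}, $d(\theta_\gamma-\theta'_\gamma)=0$.
Proposition \ref{p:key}(c) gives $A_\gamma\ne A'_\gamma$ and
$\sQ_\gamma\ne0$. Since $\gamma\notin\Sigma_3$, we have $\gamma=\alpha+\beta$
with $\alpha,\beta\in S^\circ$ and $w_{\alpha\beta}\ne w'_{\alpha\beta}$.
Since $\gamma\notin\Sigma_2$, both $\alpha$ and $\beta$ lie in $\Sigma_1$.
This contradicts Lemma \ref{l:two}(c). So $\theta=\theta'$.

Lemma \ref{l:recover} now gives an equivariant isomorphism $\Phi\colon K\to K'$
that is the identity on $\sF$. It induces a permutation $\pi$ of $\sD$
preserving each $\sD(\alpha)$, and it remains to show that $\pi$ is trivial.
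This is clear on $\sD(\alpha)$ for $\alpha\notin\Sigma_1$.
For $\alpha\in\Sigma_1$ and distinct $D,E\in\sD(\alpha)$ we have
\[j'_\alpha(\pi D,\pi E)=\Phi(j_\alpha(D,E))=j_\alpha(D,E)=j'_\alpha(D,E).\]
Comparing poles shows that $\pi$ preserves $\{D,E\}$. It cannot exchange $D$
and $E$, because $j'_\alpha(E,D)=-j'_\alpha(D,E)\ne0$.

(b) An equivariant automorphism of $K$ that fixes all colors fixes the
functions $\ell_i$. If it also fixes $\sF$ pointwise, it is trivial by
Lemma \ref{l:local}.

(c) Take $Y'=Y$, and let $\Sigma_Y$ be as in Section \ref{s:weights}.
If $\sigma(a)=1$ on $\Sigma_Y$, then all $r_\sigma$ equal 1 for the isomorphism
$a$, so $a$ is realizable by the proof of (a). Conversely, a realization of
$a$ fixes all $\ell_D(x)$ and commutes with $\ve$ and $\fg$. So it fixes the
$j_\alpha(D,E)$ and the coefficients of $\theta$, whence $\sigma(a)=1$ on
$\Sigma_Y$. The second property follows from Propositions \ref{p:support} and
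\ref{p:val}.
\end{proof}

\section{Models of an arbitrary $G$-variety}\label{s:model}

We return to the original $G$ and $Y$, and to the notation of
\ref{ss:twisted}. The passage between $G_0$ and $G_\qs$ below is the
computation of \cite[Section 3]{Bo}. The use of a quasi-trivial torus is
modelled on the treatment of $G/U$ in \cite[Section 6]{Bo}.

\begin{theorem}\label{t:model}
Let $Y$ be a normal irreducible quasi-projective $G$-variety.
Every $G_0$-equivariant $k_0$-model of $Y$ defines a $z$-twisted action of
$\Gamma$ on $\LV(Y)$ preserving $\CF(Y)$. Conversely, every such action is
conjugate under $T(k)$ to one defined by a $G_0$-equivariant $k_0$-model.
\end{theorem}

\begin{proof}
Let $\mathcal{R}_s$ be the set of $s$-semilinear field automorphisms $\mu$ of
$K$ such that $\mu(g\cdot\varphi)={}^sg\cdot\mu(\varphi)$ for all $g\in G(k)$
and $\varphi\in K$. Such a $\mu$ induces an $s$-semi-automorphism of $\LV(Y)$,
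which we again call realizable. Let ${}^sY$ be the $G$-variety obtained from
$Y$ by base change along $s$, using $G_\qs$. An $s$-semi-automorphism of
$\LV(Y)$ is the same thing as an isomorphism $\LV({}^sY)\to\LV(Y)$.
So by Theorem \ref{t:unique} it becomes realizable after multiplication by an
element of $T(k)$, and realizations are unique. Note that
$m\circ a={}^sa\circ m$ for every $s$-semi-automorphism $m$ and every
$a\in T(k)$.

Given $\mu_s\in\mathcal{R}_s$ for all $s$, put $\mu_s^0=\ctil_s\circ\mu_s$.
Then $\mu^0_s$ is compatible with the Galois action defined by $G_0$, and
\[\mu^0_s\mu^0_t=\ctil_{st}\circ z_{s,t}\circ\mu_s\mu_t.\]
So $\mu^0$ is an action of $\Gamma$ if and only if
\begin{equation}\label{e:twisted}
\mu_{st}=z_{s,t}\circ\mu_s\mu_t\quad\text{for all }s,t\in\Gamma.
\end{equation}
A $G_0$-equivariant model gives such an action $\mu^0$. The maps
$\mu_s=\ctil_s^{-1}\circ\mu^0_s$ then induce a $z$-twisted action on $\LV(Y)$
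preserving $\CF(Y)$. This proves the first assertion.

Conversely, let $(m_s)$ be a $z$-twisted action preserving $\CF(Y)$.

\emph{Step 1: $m_s$ is realizable for $s$ near 1.}
Over some finite extension $k_1/k_0$, the variety $Y$ has a model that is
equivariant for $G_\qs\times_{k_0}k_1$. It gives elements
$\mu^1_s\in\mathcal{R}_s$ for $s\in\Gal(k/k_1)$. Choose finitely many elements
of $\sF$ that generate its fraction field over $k$. For $s$ in a small open
subgroup, both $m_s$ and $\mu^1_s$ fix these elements, so they agree on $\sF$.
Shrinking the subgroup, we may assume that it acts trivially on $S$, and that
both maps fix pointwise each $\sD(\alpha)$ with at most two elements.
By Lemma \ref{l:rank-one}(d), they agree on the other colors as well.
So $m_s$ is induced by $\mu^1_s$ for $s$ near 1.

\emph{Step 2: a quasi-trivial torus.}
Let $Z_Y\subset T$ be the common kernel of the characters in $\Sigma_Y$.
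By Theorem \ref{t:unique}(c), $Z_Y(k)$ is the group of realizable elements of
$T(k)$. In particular, $Z_Y$ contains $Z(G)$. For each $s$ there is a
realizable $s$-semi-automorphism, and conjugation by it shows that
${}^sZ_Y=Z_Y$. Hence the lattice $\Z\Sigma_Y$ is $\Gamma$-stable.
Each $m_s$ preserves $\sV$, so the cone $\Q_{\ge0}\Sigma_Y$ is $\Gamma$-stable
too, again by Theorem \ref{t:unique}(c). The intersection of the lattice and
the cone is the free monoid on $\Sigma_Y$. Therefore $\Gamma$ permutes
$\Sigma_Y$. Thus $\overline T=T/Z_Y$ is a quasi-trivial $k_0$-torus, and
$H^1(k_0,\overline T)=1$ by Shapiro's lemma and Hilbert's Theorem 90.

\emph{Step 3: correcting the action.}
Choose $a_s\in T(k)$ such that $a_sm_s$ is realizable. Its image
$\bar a_s\in\overline T(k)$ does not depend on the choice. We have
\[(a_sm_s)(a_tm_t)=a_s\cdot{}^sa_t\cdot z_{s,t}^{-1}\cdot m_{st}\]
and $z_{s,t}\in Z_Y(k)$. So $\bar a_{st}=\bar a_s\cdot{}^s\bar a_t$.
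By Step 1 this cocycle is trivial near 1, hence locally constant.
By Step 2 there is $a\in T(k)$ such that $a\cdot{}^sa^{-1}$ maps to $\bar a_s$
for all $s$. Then every
\[a\,m_s\,a^{-1}=(a\cdot{}^sa^{-1})\,m_s\]
is realizable. Let $\mu_s\in\mathcal{R}_s$ be its realization.

\emph{Step 4: descent.}
The family $(am_sa^{-1})$ is a $z$-twisted action. By uniqueness of
realizations, \eqref{e:twisted} holds, so $\mu^0$ is an action of $\Gamma$ on
$K$. Each $\mu_s$ preserves $\CF(Y)$. By \ref{ss:CF}, applied to ${}^sY$ and
$Y$, it comes from a semilinear automorphism of $Y$. Hence so does $\mu^0_s$.
For $s$ near 1 we have ${}^sa=a$ and $\ctil_s=1$, so $\mu^0_s=\mu^1_s$.
Thus $\mu^0$ is a semilinear action on $Y$ that is compatible with $G_0$, and
on an open subgroup it comes from a model over a finite extension of $k_0$.
Since $Y$ is quasi-projective, Galois descent
(\cite[Lemme 2.12]{BS}, \cite[Section 2]{BG}) yields a $G_0$-equivariant
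$k_0$-model inducing $\mu^0$. The twisted action that it defines is
$(am_sa^{-1})$.
\end{proof}

\end{document}
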